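\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[subsection]{Example}
\numberwithin{equation}{subsection}

\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cotens}{\mathbin{\square}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sq}{Sq}

\begin{document}

\title[Unbounded $\tau$-torsion]{Unbounded $\tau$-torsion in the cohomology of
the motivic Steenrod algebra and in the motivic stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

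\begin{abstract}
Working over $\Spec \C$ and at the prime $2$, we show that for every $n \geq 1$
the cohomology of the motivic Steenrod algebra contains an element that is
annihilated by $\tau^n$ but not by $\tau^{n-1}$. We prove the same statement
for the stable motivic homotopy groups. Equivalently, the classical
Adams--Novikov spectral sequence for the sphere has arbitrarily long
differentials.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Ext$ be the cohomology of the mod $2$ motivic Steenrod algebra over
$\Spec \C$. It is a module over $\M_2 = \F_2[\tau]$, and inverting $\tau$
recovers the cohomology of the classical Steenrod algebra. Thus the
$\tau$-torsion is the part of $\Ext$ that is invisible classically.

Isaksen \cite{I1} computed $\Ext$ through the 70-stem. The cyclic modules that
occur in that range are $\M_2$, $\M_2/\tau$, $\M_2/\tau^2$, and $\M_2/\tau^3$.
Following \cite{DI}, he asked for elements that are annihilated by $\tau^n$ but
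not by $\tau^{n-1}$ for large $n$, both in $\Ext$ and in stable motivic homotopy
\cite[Section 1.2]{I1}.

Machine computations have since carried $\Ext$ through the 110-stem \cite{IWX}.
Several infinite parts of $\Ext$ are also understood, including the
$h_1$-localization \cite{GI}, the $v_1$-periodic region \cite{Li}, and families
related to the wedge \cite{Th} \cite{IKLRZ}. We are not aware of an earlier
result that produces $\tau$-torsion of unbounded order in either setting.
This article answers both forms of the question, for all $n$.

\begin{thm}
\label{thm:ext}
For every $t \geq 1$, there is an element $z_t$ of $\Ext$ such that each power
of $z_t$ generates a direct summand $\M_2/\tau^n$ with
$2^{t-1} \leq n < \infty$. In particular, for every $n \geq 1$, some element of
$\Ext$ is annihilated by $\tau^n$ but not by $\tau^{n-1}$.
\end{thm}

\begin{thm}
\label{thm:homotopy}
For every $n \geq 1$, some element of the homotopy of the $2$-complete motivic
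sphere over $\Spec \C$ is annihilated by $\tau^n$ but not by $\tau^{n-1}$.
\end{thm}

Theorem \ref{thm:homotopy} is not a formal consequence of Theorem \ref{thm:ext},
because Adams differentials can destroy torsion classes or lower their orders.
We deduce it from a statement in classical homotopy theory.

\begin{thm}
\label{thm:ANSS}
Every finite page of the $2$-primary Adams--Novikov spectral sequence for the
sphere contains a non-nilpotent element in a positive stem. Consequently, the
differential $d_r$ is non-zero for infinitely many $r$.
\end{thm}

The elements $z_t$ come from Palmieri's Quillen stratification of the Steenrod
algebra \cite{P}, by way of the Chow degree zero isomorphism of \cite{I1}. We
detect their $\tau$-multiples in a small quotient $D$ of the dual motivic
Steenrod algebra. Most of our work goes into showing that this detection is
unaffected by short Adams differentials when $t$ is large.

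Our results have some limits. We do not determine the exact order of $z_t$, and
we do not decide whether every $\M_2/\tau^n$ occurs as a direct summand.
Palmieri's theorem does not specify the stem of $z_t$. Finally, \cite{I1}
suggests looking for high torsion near the powers $g^{2^k}$; our elements arise
in a different way, and we say nothing about that location.

\subsection{Outline}

Section \ref{sctn:review} collects the results that we quote. In Section
\ref{sctn:D}, we study the cohomology of $D$ and prove Theorem \ref{thm:ext}.

In Section \ref{sctn:lift}, we lift a power of $z_t$ to the Adams--Novikov
$E_2$-term. Lifting periodicity operators from the Steenrod algebra to
$BP_*BP$ is the subject of Krause's thesis \cite{K}, and we do not claim priority
for Proposition \ref{prop:lift}. We give a direct proof. Its use of an
auxiliary comodule with a vanishing line of small slope follows ideas of
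J.\ Smith and of Hopkins and Ravenel \cite{R2}.

Section \ref{sctn:Adams} deals with Adams differentials. We realize the
localized cohomology of $D$ through a bounded number of stages of the Adams
filtration. The obstruction theories are those of Toda and of Goerss and
Hopkins, in the form given by Pstr\k{a}gowski and VanKoughnett \cite{PV}. The
choice of an intermediate ring was suggested by the spectra $y(n)$ of Mahowald,
Ravenel, and Shick \cite{MRS}. The main new point is that the obstruction groups
vanish, for reasons having to do with binary expansions.

Section \ref{sctn:proofs} assembles the proofs of Theorems \ref{thm:homotopy}
and \ref{thm:ANSS}.

\subsection{Some examples}

\begin{ex}
For $t = 1$, the quotient $D$ is dual to motivic $A(1)$, and one can take
$z_1 = h_1^4$. This element generates a copy of $\M_2/\tau$, so the bound in
Theorem \ref{thm:ext} is attained.
\end{ex}

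\begin{ex}
For $t = 2$, the element $g_2$ in the 44-stem has May representative
$h_{22}^4$, and it restricts to the class called $h^4$ in Section \ref{sctn:D}.
Lemma \ref{lem:detect} shows that $\tau g_2^m$ is non-zero for every $m$.
\end{ex}

\section{Foundations}
\label{sctn:review}

An element of $\Ext$ has a stem $s$, a filtration $f$, and a weight $w$. Its
\emph{internal degree} is $d = s+f$, and its \emph{Chow degree} is $d - 2w$.
We write $H^*(\Gamma)$ for the cohomology of a Hopf algebra $\Gamma$, computed
from the cobar complex.

\subsection{The dual Steenrod algebra}

By Voevodsky \cite{V}, the dual motivic Steenrod algebra is
\[
A_* = \M_2[\tau_0, \tau_1, \ldots, \xi_1, \xi_2, \ldots]/
(\tau_i^2 = \tau \xi_{i+1}),
\]
with $\xi_0 = 1$ and
\[
\Delta \tau_n = \tau_n \otimes 1 + \sum_i \xi_{n-i}^{2^i} \otimes \tau_i,
\qquad
\Delta \xi_n = \sum_i \xi_{n-i}^{2^i} \otimes \xi_i.
\]
The elements $\tau$, $\tau_{i-1}$, $\xi_i$ have internal degrees $0$, $2^i-1$,
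$2(2^i-1)$, and Chow degrees $2$, $1$, $0$. Setting $\tau = 1$ gives the
classical dual Steenrod algebra $A_*^{\cl} = \F_2[\zeta_1, \zeta_2, \ldots]$,
with $\tau_{i-1} \mapsto \zeta_i$ and $\xi_i \mapsto \zeta_i^2$.

The part of $A_*$ in Chow degree zero is $P = \F_2[\xi_1, \xi_2, \ldots]$, a
copy of $A_*^{\cl}$ with degrees doubled. Hence $\Ext = H^*(A_*)$ vanishes in
negative Chow degrees and equals $H^*(P)$ in Chow degree zero \cite{I1}.

The May $E_1$-term \cite{DI} is polynomial over $\M_2$ on classes
$h_{i0} = [\tau_{i-1}]$ and $h_{ij} = [\xi_i^{2^{j-1}}]$ for $j \geq 1$. The
class $h_{ij}$ has internal degree $2^j(2^i-1)$. Its Chow degree is $1$ if
$j = 0$, and is $0$ otherwise. For the quotients of $A_*$ used below, the May
$E_1$-term is polynomial on those $h_{ij}$ whose representatives are non-zero
in the quotient.

\subsection{Palmieri's classes}

For $n \geq 1$, let
\[
E(n) = \F_2[\zeta_n, \zeta_{n+1}, \ldots]/(\zeta_i^{2^n} : i \geq n).
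\]
These are the maximal elementary quotients of $A_*^{\cl}$. Palmieri proves that
restriction is an $F$-isomorphism from $H^*(A_*^{\cl})$ to the invariants in the
limit of the cohomologies of the elementary quotients, and that
$[\zeta_t^{2^{t-1}}]$ is an invariant. We need the following consequences.

\begin{thm}[\cite{P}]
\label{thm:Palmieri}
\mbox{}
\begin{enumerate}
\item
An element of $H^*(A_*^{\cl})$ that restricts to zero on every $E(n)$ is
nilpotent.
\item
For each $t \geq 1$, some element of $H^*(A_*^{\cl})$ restricts to a positive
power of $[\zeta_t^{2^{t-1}}]$ on $E(t)$, and to zero on $E(n)$ for $n \neq t$.
\end{enumerate}
\end{thm}

Regard $E(n)$ also as a quotient of $P$, by renaming $\zeta_i$ as $\xi_i$. Let
$z_t$ in $H^*(P) \subset \Ext$ correspond to the element in part (2).

\begin{lemma}
\label{lem:torsion}
Some power of $z_t$ is annihilated by a power of $\tau$.
\end{lemma}

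\begin{proof}
The composition $P \to A_*^{\cl} \to E(n)$ takes $\xi_i$ to $\zeta_i^2$, so it
factors through the quotient of $E(n)$ in which all $\xi_i^{2^{n-1}}$ vanish.
The restriction of $z_t$ to this quotient is zero, even when $n = t$. By Theorem
\ref{thm:Palmieri}(1), the image of $z_t$ in $H^*(A_*^{\cl})$ is nilpotent.
\end{proof}

From now on, we replace $z_t$ by such a power.

\subsection{The Adams--Novikov spectral sequence}
\label{subsctn:ANSS}

Let $S$ be the $2$-complete motivic sphere. We use the following facts
\cite{HKO} \cite[Chapter 6]{I2} \cite{GWX}.
\begin{enumerate}
\item
The group $\pi_{2w-f,w}(S/\tau)$ is the $2$-completion of
$\Ext^{f,2w}_{BP_*BP}(BP_*,BP_*)$, and the $\tau$-Bockstein spectral sequence is
the classical Adams--Novikov spectral sequence. A class $\theta$ in $E_2$ lies
in the subgroup of boundaries of $d_3, \ldots, d_{2k+1}$ if and only if it is the
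reduction modulo $\tau$ of an element that is annihilated by $\tau^k$.
\item
Let $I = (2, v_1, v_2, \ldots)$. The isomorphism $BP_*BP/I \cong P$ induces the
Thom reduction $\Ext_{BP_*BP}(BP_*,BP_*) \to H^*(P)$. If $\gamma$ in
$\pi_{2w-f,w} S$ reduces to $\theta$, then $\gamma$ has Adams filtration at
least $f$, and it is represented in filtration $f$ by the Thom reduction of
$\theta$.
\end{enumerate}

\subsection{Cobar algebras and cells}

We will work with spectra $X = \{X^{d,w}\}$ graded by internal degree and
weight. An element of $\pi_s X^{d,w}$ has stem $s$ and filtration $d-s$.
A bigraded $\F_2$-algebra is regarded as such an object, concentrated in
filtration zero. The notation $\Hom$ denotes the spectrum of degree-preserving
maps, and commutative means $E_\infty$.

Let $\Gamma$ be a connected commutative Hopf algebra over $\M_2$ that is free of
finite type. Totalizing its cosimplicial cobar construction gives a commutative
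algebra $C(\Gamma)$ whose homotopy is $H^*(\Gamma)$.

\begin{lemma}
\label{lem:cells}
\mbox{}
\begin{enumerate}
\item
Let $E$ be a commutative algebra and $X$ an $E$-module, both concentrated in
internal degrees $d \geq 0$, with $E^{0,*} = \M_2$. Then $X$ has an exhaustive
increasing filtration with quotients
$E \otimes_{\M_2} (\M_2 \otimes_E X)^{d,*}$.
\item
If $\Gamma \to \Gamma'$ is a surjection of Hopf algebras as above, then
\[
\M_2 \otimes_{C(\Gamma)} C(\Gamma') \simeq \Gamma \cotens_{\Gamma'} \M_2.
\]
This is a free $\M_2$-module, and its tensor product with $\Gamma'$ is
additively isomorphic to $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the cofiber of $E \otimes_{\M_2} X^{0,*} \to X$ is concentrated in
positive internal degrees. Repeat the construction on this cofiber.

For (2), the Milnor--Moore theorem and change of rings \cite[Appendix A1]{R1}
give the additive statement and an equivalence
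$C(\Gamma') \simeq C(\Gamma; \Gamma \cotens_{\Gamma'} \M_2)$. The natural map
$\M_2 \otimes_{C(\Gamma)} C(\Gamma; V) \to V$ is an equivalence for $V = \M_2$.
Filtering by internal degree, it is an equivalence for every bounded below
comodule $V$ that is $\M_2$-free of finite type.
\end{proof}

Since $\M_2$ is a principal ideal domain, in finite type situations the
quotients in (1) are sums of shifts of $E$ and of $E/\tau^m$. We call these
summands the \emph{cells} of $X$. If $\pi_{-2}\Hom_E(-,Y)$ vanishes on every cell
of $X$, then it vanishes on $X$. There is no $\lim^1$ term, because the same
hypothesis makes the tower of groups $\pi_{-1}$ surjective.

\section{Computing with a small quotient of $A_*$}
\label{sctn:D}

Fix $t \geq 1$, and write $T = 2^t$. Set
\[
D = \M_2[\tau_{t-1}, \xi_t, \tau_{2t-1}]/
(\tau_{t-1}^2 = \tau \xi_t,\ \xi_t^{T},\ \tau_{2t-1}^2).
\]
The coproduct formulas show that $D$ is a quotient Hopf algebra of $A_*$. The
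elements $\tau_{t-1}$ and $\xi_t$ are primitive, and the reduced coproduct of
$\tau_{2t-1}$ is $\xi_t^{T/2} \otimes \tau_{t-1}$.

\subsection{Degrees}

The May $E_1$-term for $D$ is $\M_2[y_0, \ldots, y_t, x]$, where $y_j = h_{tj}$
and $x = h_{2t,0}$. We write $h$ for $y_t$. It is a permanent cycle, and $z_t$
restricts to a power of $h$.

A monomial $\tau^k x^e y_0^{a_0} \cdots y_t^{a_t}$ of filtration $f$ has Chow
degree $2k + e + a_0$ and internal degree $(T-1)\rho$, where
\begin{equation}
\label{eq:rho}
\rho = (T+1)e + \sum_{j \leq t} 2^j a_j
= Tf + e - \sum_{j<t} (T - 2^j) a_j.
\end{equation}
These formulas remain valid for negative $a_t$.

\begin{lemma}
\label{lem:detect}
If $c < 2^{t-1}$, then $\tau^c h^m$ is non-zero in $H^*(D)$ for all $m \geq 0$.
\end{lemma}

\begin{proof}
A May differential hitting $\tau^c h^m$ would have a source with $f = m-1$,
$\rho = Tm$, and Chow degree $2c$. By \eqref{eq:rho}, a monomial with these
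values of $f$ and $\rho$ has $e \geq T$. Its Chow degree is then at least
$T > 2c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
By Lemmas \ref{lem:torsion} and \ref{lem:detect}, each power $z_t^m$ generates a
submodule $\M_2/\tau^n$ with $2^{t-1} \leq n < \infty$. The part of $\Ext$ with
the same stem and filtration is a finite sum of graded cyclic $\M_2$-modules.
Since $z_t^m$ has the lowest possible Chow degree, it is a sum of some of their
generators. Replacing one of maximal order among these by $z_t^m$ exhibits
the submodule as a summand. The last claim follows by taking suitable
$\tau$-multiples.
\end{proof}

\subsection{Inverting $h$}

Later we will need a better bound than the May $E_1$-term.

\begin{lemma}
\label{lem:monomials}
Every non-zero homogeneous element of $H^*(D)[h^{-1}]$ has the same degree as a
monomial
\[
\tau^k x^e y_i^{a_i} \cdots y_{t-1}^{a_{t-1}} h^{a_t}
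\]
in which $1 \leq i \leq t$, $k < 2^{i-1}$, $2^{i+1}$ divides $e$, $a_t$ is an
integer, and $a_i \geq 1$ if $i < t$.
\end{lemma}

\begin{proof}
Let $D' \subset D$ be generated by $\tau_{t-1}$ and $\xi_t$, so that
$H^*(D') = \M_2[y_0, \ldots, y_t]$. The quotient of $D$ by $D'$ is exterior, with
cohomology $\M_2[x]$. In the Cartan--Eilenberg spectral sequence, $x$
transgresses to $\phi_0 = y_0 h$. By the Kudo transgression theorem \cite{Ma},
$x^{2^j}$ transgresses to $\phi_j$, where $\phi_{j+1}$ is the cup-one square of
$\phi_j$. We have $\Sq^0 y_0 = \tau y_1$, $\Sq^0 y_j = y_{j+1}$ for $0<j<t$, and
$\Sq^0 h = 0$. The Cartan formula gives
\[
\phi_j = \tau^{2^{j-1}} y_j h^{2^j} \quad (1 \leq j \leq t),
\qquad \phi_j = 0 \quad (j > t).
\]

A transgressing cochain for $x^{2^j}$ gives a map of $C(D')$-modules from the
cofiber of $\phi_j$ to $C(D)$. Multiplying these gives a map from the tensor
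product of all the cofibers to $C(D)$. After applying
$\M_2 \otimes_{C(D')} -$, it becomes the additive isomorphism
$\bigotimes_j \M_2\{1, x^{2^j}\} \to \M_2[x]$. Hence it is an equivalence. It
follows that $H^*(D)[h^{-1}]$ has an associated graded that is a subquotient of
the Koszul homology of the sequence $(\phi_j)$ on $H^*(D')[h^{-1}]$.

Up to powers of the unit $h$, this Koszul complex is a tensor product over
$\M_2$ of free complexes $K_j$. For $j < t$, we have
$K_j = \M_2[y_j]\{1, x^{2^j}\}$, which splits as $\M_2 \oplus K_j^+$. The complex
$K_0^+$ is acyclic. For $0<j<t$, the complex $K_j^+$ is quasi-isomorphic to
$y_j \M_2[y_j]/\tau^{2^{j-1}}$. Finally, $K_t$ is quasi-isomorphic to
$\M_2[h^{\pm 1}]/\tau^{2^{t-1}}$, and $K_j = \M_2\{1, x^{2^j}\}$ for $j > t$.

Decompose the tensor product according to the least $i$ for which the factor
$K_i^+$ is used, taking $i = t$ if there is none. The summand $i = 0$ is acyclic.
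In every other summand, replacing the $i$th factor by its homology leaves a
complex spanned by the monomials in the statement.
\end{proof}

\section{Lifting to the Adams--Novikov $E_2$-term}
\label{sctn:lift}

In this section, $t \geq 2$. We write $\Ext(M)$ for $\Ext_{BP_*BP}(BP_*,M)$, and
$I_n$ for $(v_0, \ldots, v_{n-1})$, where $v_0 = 2$. Let $G_n$ be the strict
Morava stabilizer group of height $n$. It lies in a division algebra, and at the
prime $2$ it contains $-1$.

\begin{lemma}
\label{lem:W}
There is a non-zero comodule $W$, finitely generated and free over $BP_*$, such
that:
\begin{enumerate}
\item
for every $n \geq 1$, the element $-1$ of $G_n$ acts trivially on
$K(n)_* \otimes_{BP_*} W$;
\item
the image of $z_t$ in $H^*(P; \End(W)/I)$ is nilpotent.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $k$ so that $m = 2^{k+1}$ exceeds the internal degree of $z_t$. Let
$X = BP_*(\mathbb{H}P^m)$, which is free of rank $m+1$. Let $W$ be the Weyl
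module of $X$ with highest weight $(m-1) \cdot (m, m-1, \ldots, 1, 0)$. This
construction commutes with base change, so $W$ is a comodule.

The image of $K(n)^* \mathbb{H}P^\infty$ in $K(n)^* \C P^\infty = K(n)^*[[u]]$ is
topologically generated by $u \cdot [-1](u)$, which is fixed by
$u \mapsto [-1](u)$. This proves (1).

Now $X/I$ is a comodule over $P' = \F_2[\xi_1^2, \xi_2^2, \ldots]$, which is a
copy of $A_*^{\cl}$ with degrees multiplied by four. The finite group scheme
corresponding to the subalgebra $A(k)$ of the dual of $P'$ has height $k+1$,
and it acts faithfully on $X/I$. It therefore embeds in the $(k+1)$st Frobenius
kernel of $GL(X/I)$. But $W/I$ is the Steinberg module, which is projective over
that Frobenius kernel \cite[II.3.18 and II.10.2]{J}. Hence $W/I$ and $\End(W)/I$
are free over $A(k)$. By the Anderson--Davis vanishing theorem \cite{AD}, there
is a constant $\kappa$ such that $H^i(P'; \End(W)/I)$ vanishes in internal
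degrees less than $mi - \kappa$.

The same bound holds for the $E_2$-term of the Cartan--Eilenberg spectral
sequence
\[
H^i \big( P'; H^j(E(1)) \otimes \End(W)/I \big) \Longrightarrow
H^{i+j}(P; \End(W)/I),
\]
because $H^j(E(1))$ is filtered by trivial comodules in non-negative degrees.
Since $t \geq 2$, the class $z_t$ restricts to zero on $E(1)$. Thus $z_t^b$ has
Cartan--Eilenberg filtration $i \geq b$, while its internal degree is at most
$(m-1)b$. Its image vanishes for $b > \kappa$.
\end{proof}

Let $V$ be the cokernel of the unit $BP_* \to \End(W)$. It is free over $BP_*$.
Let $\omega$ in $\Ext^1(V^\vee)$ classify the extension
$0 \to BP_* \to \End(W) \to V \to 0$.

\begin{lemma}
\label{lem:omega}
For each $n \geq 0$, there are $a, e \geq 1$ such that
$v_n^a \omega^{\otimes e} = 0$ in $\Ext((V^\vee)^{\otimes e}/I_n)$.
\end{lemma}

\begin{proof}
For $n = 0$, this holds because $\Ext^1$ vanishes rationally. Let $n \geq 1$.
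By Morava's change of rings \cite[Sections 6.1 and 6.2]{R1}, a homogeneous class
is annihilated by a power of $v_n$ if its image in the continuous cohomology of
$G_n$ is zero. Here the coefficients are obtained by tensoring with $K(n)_*$,
setting $v_n = 1$, and extending scalars to $\F_{2^n}$.

Choose an open normal subgroup $U$ of $G_n$ that acts trivially on the
representation associated to $W$. The only solutions of $g^2 = 1$ in $G_n$ are
$\pm 1$. By compactness, there is an open normal subgroup $U' \subset U$ such
that $g^2 \in U'$ implies $g \in \{\pm 1\} U$. By Lemma \ref{lem:W}(1), every
elementary abelian $2$-subgroup of the finite group $G_n/U'$ acts trivially on
the representation. Thus $\omega$ restricts to zero on all such subgroups.

For a finite group, every sufficiently long Yoneda product of classes with this
property is zero, for arbitrary coefficient modules \cite{C}. Hence some
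$\omega^{\otimes e}$ vanishes for $G_n/U'$, and therefore for $G_n$.
\end{proof}

\begin{prop}
\label{prop:lift}
Some power of $z_t$ is the Thom reduction of an element of $\Ext(BP_*)$.
\end{prop}

\begin{proof}
For an invariant ideal $J$, say that an element of $\Ext(BP_*/J)$ is
\emph{$W$-nilpotent} if its image in $\Ext(\End(W)/J)$ is nilpotent. We show by
descending induction on $n$ that a power of $z_t$ lifts to a $W$-nilpotent
element of $\Ext(BP_*/I_n)$. For large $n$ this follows from Lemma
\ref{lem:W}(2), since $I/I_n$ is concentrated in degrees at least $|v_n|$.

Write $\Lambda = BP_*/I_n$ and $v = v_n$, and choose $a$ and $e$ as in Lemma
\ref{lem:omega}. Let $\theta$ in $\Ext(\Lambda/v)$ be $W$-nilpotent. The
connecting map $\Ext(\Lambda/v^j) \to \Ext(\Lambda/v)$ is a derivation with
values in an $\F_2$-vector space, so it vanishes on squares. Hence some power of
$\theta$ lifts to an element $\sigma$ of $\Ext(\Lambda/v^{a+1})$.

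The element $\sigma$ is $W$-nilpotent, because $v$ is nilpotent in
$\Lambda/v^{a+1}$. After passing to a power, its image in
$\Ext(\End(W) \otimes \Lambda/v^{a+1})$ is zero. Then $\sigma$ is obtained by
pairing $\omega$ with an element of $\Ext(V \otimes \Lambda/v^{a+1})$. So
$\sigma^e$ is obtained by pairing $\omega^{\otimes e}$ with another class, and
$v^a \sigma^e = 0$.

Multiplication by $v^a$ on $\Lambda/v^{a+1}$ is the reduction to $\Lambda/v$
followed by the first map in
\[
0 \to \Lambda/v \to \Lambda/v^{a+1} \to \Lambda/v^a \to 0.
\]
Thus the reduction of $\sigma^e$ lies in the image of the connecting map
$\Ext(\Lambda/v^a) \to \Ext(\Lambda/v)$. This map factors through the connecting
map $\Ext(\Lambda/v^a) \to \Ext(\Lambda)$. We obtain an element $\theta'$ of
$\Ext(\Lambda)$ that reduces to a power of $\theta$ and satisfies
$v^a \theta' = 0$.

Finally, some power $(\theta')^b$ becomes divisible by $v$ in
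$\Ext(\End(W) \otimes \Lambda)$. Then $(\theta')^{ab+1}$ becomes zero there, so
$\theta'$ is $W$-nilpotent.
\end{proof}

\section{Adams differentials}
\label{sctn:Adams}

Throughout this section, fix $c \geq 1$ and set
\[
r = 2c+1, \qquad q = 2c+6, \qquad t \geq 4q, \qquad T = 2^t.
\]

\subsection{The filtered sphere}
\label{subsctn:filtered}

We use the model of \cite{GIKR} for $2$-complete cellular motivic spectra, so
that motivic commutative algebras have underlying commutative algebras in
weight-graded spectra. Define
\[
\bS^{d} = \Tot \big( \tau_{\geq d} (H\F_2^{\wedge \bullet + 1}) \big),
\]
where $H\F_2$ is motivic and the connective cover is taken in each weight.
Then $\bS$ is a commutative algebra in filtered weight-graded spectra. We call
the index $d$ the internal degree. For an $\bS$-module $X$, write
$X(n)^d = X^{d+n}$, and let $\lambda \colon X(1) \to X$ be the structure map.
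Unadorned tensor products are now over $\bS$.

We have $\bS/\lambda \simeq C(A_*)$, and the $\lambda$-Bockstein spectral
sequence is the motivic Adams spectral sequence. There is a ring map
$\pi_{*,*} S \to \pi_* \bS^0$, and $\bS^d = \bS^0$ for $d \leq 0$.

Give $\bS$-modules the $t$-structure generated by the shifts of $\bS$ whose
generators have filtration zero. It is compatible with tensor products. A module
is $0$-truncated when its homotopy lies in non-negative filtrations. Since
$\bS(n)$ is $n$-connective and $\bS/\lambda$ is $0$-truncated, the quotient
$\bS_n = \bS/\lambda^n$ is the $(n-1)$-truncation of $\bS$. This has two
consequences.
\begin{enumerate}
\item
Each $\bS_n$ is a commutative algebra, and $\bS_{n+1} \to \bS_n$ is a square-zero
extension by $\bS_1(n)$ \cite[Section 7.4.1]{Lu}.
\item
The fiber of $\bS_1 \otimes \bS_n \to \bS_1$ is $\Sigma \bS_1(n)$. It lies in a
shift of the heart, so $\bS_1 \otimes \bS_n$ acts on it through $\bS_1$.
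\end{enumerate}
Note also that each $\bS_n$ is concentrated in non-negative stems.

The goal of this section is the following result.

\begin{prop}
\label{prop:Adams}
Let $\alpha$ be a homogeneous element of $\pi_* \bS$ whose reduction modulo
$\lambda$ has non-zero image in $H^*(D)[h^{-1}]$. Then
$\lambda^{2c} \alpha \neq 0$.
\end{prop}

We first construct a ring, and then a module over it. Both steps use the
following fact about binary expansions.

\begin{lemma}
\label{lem:digits}
If a sum of $J$ powers of $2$ is congruent to $-u$ modulo $T$, where
$1 \leq u \leq T$, then $J \geq t - \log_2 u$.
\end{lemma}

\begin{proof}
The sum has at most $J$ non-zero binary digits. The number of non-zero digits of
$T - u = (T-1) - (u-1)$ is $t$ minus the number for $u-1$, and the latter is at
most $\log_2 u$.
\end{proof}

\subsection{An intermediate ring}

Let $L$ consist of $t$ and all integers $b \geq 2t-q$. Let $B$ be the quotient of
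$A_*$ by the elements $\tau_{b-1}$ and $\xi_b$ with $b \notin L$. Since $L$ is
closed under addition, $B$ is a Hopf algebra. It surjects onto $D$. Set
$R_1 = C(B)$, a commutative $\bS_1$-algebra.

\begin{lemma}
\label{lem:HH}
Let $E = R_1 \otimes_{\bS_1} R_1$, and let $\Omega$ be the fiber of the
multiplication $E \to R_1$. Then $\pi_{-2} \Hom_E(\Omega, R_1(n)) = 0$ for
$1 \leq n \leq 2c$.
\end{lemma}

\begin{proof}
Let $O = A_* \cotens_B \M_2$. By Lemma \ref{lem:cells}(2) and base change along
the augmentation of one factor of $E$, we have
$\M_2 \otimes_E R_1 \simeq \M_2 \otimes_O \M_2$. So the cells of $\Omega$
correspond to the cyclic summands of $\Tor^O_J(\M_2,\M_2)$ with $J \geq 1$.
A generator of internal degree $d$ and Chow degree $\chi_0 \geq 0$ gives a cell
generated in stem $d + J - 1$.

First consider a summand $\M_2/\tau^m$. Its contribution is the part of
$H^*(B; \M_2/\tau^m)$ in filtration $f = n + 2 - J$ and Chow degree
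$\chi_0 + 2m + n$, in a certain internal degree. The May $E_1$-term shows that
this cohomology is concentrated in Chow degrees at most $f + 2(m-1)$. Since
$\chi_0 + J > 0$, the contribution is zero.

Next consider a free summand. Its contribution lies in $H^*(B)$, in filtration
$f = n + 3 - J$ and internal degree $d + n$. On setting $\tau = 1$, the algebra
$O$ becomes polynomial on generators of degree $2^b - 1$ for $b \notin L$.
Indeed, the coproduct followed by the two projections is an isomorphism of
comodule algebras
\[
A_*^{\cl} \to \F_2[\zeta_b : b \notin L] \otimes \F_2[\zeta_b : b \in L],
\]
since it is an isomorphism on indecomposables. So $d = \sum_{b \in F} (2^b-1)$
for a set $F$ of $J$ positive integers less than $2t-q$.

If the contribution is non-zero, then the May $E_1$-term for $B$ gives
\[
d + n = \sum_{\nu=1}^f 2^{j_\nu}(2^{i_\nu} - 1)
\]
with all $i_\nu \geq t$. Since $n - J = f - 3$, this can be written as
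\begin{equation}
\label{eq:digits}
\sum_{b \in F} 2^b + u = \sum_{\nu=1}^f 2^{i_\nu + j_\nu},
\qquad \text{where } u = \sum_{\nu=1}^f 2^{j_\nu} + f - 3.
\end{equation}
The right side is divisible by $T$. Also $d + n < 2^{2t-q+1}$, so
$f \leq \sum_\nu 2^{j_\nu} < 2^{t-q+2}$ and $u < 2^{t-q+3}$. If $u \geq 1$, then
Lemma \ref{lem:digits} gives $J > q - 3 \geq n+3$. This is impossible because
$f \geq 0$.

If $u \leq 0$, then $f \leq 1$. When $f = 0$, equation \eqref{eq:digits} says
that the even number $\sum_{b \in F} 2^b$ equals $3$. When $f = 1$, we have
$u = 0$ or $u = -1$, so $\sum_{b \in F} 2^b$ has at most two non-zero binary
digits. But it has $J = n+2 \geq 3$ of them.
\end{proof}

\begin{lemma}
\label{lem:ring}
There is an $E_1$-algebra $R$ over $\bS_r$, concentrated in non-negative stems,
such that $\bS_1 \otimes_{\bS_r} R \simeq R_1$ as $E_1$-algebras over $\bS_1$.
\end{lemma}

\begin{proof}
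This is the usual obstruction argument; compare \cite{PV}. Suppose that we have
such an algebra $R_n$ over $\bS_n$, with $1 \leq n < r$. Write $\bS_{n+1}$ as the
pullback of two maps
\[
\delta, \delta_0 \colon \bS_n \to \bS_n \oplus \Sigma \bS_1(n),
\]
where $\delta_0$ is the trivial derivation. Let $\delta^* R_n$ be the base change
along $\delta$, regarded as an $\bS_n$-algebra through $\delta_0$. Then
$\delta^* R_n \to R_n$ is a square-zero extension by $\Sigma R_1(n)$.

The $E_1$ cotangent complex of an algebra is the fiber of its multiplication map
\cite[Section 7.3.5]{Lu}. By base change to $\bS_1$, the extension is therefore
classified by an element of $\pi_{-2}\Hom_E(\Omega, R_1(n))$. This group is zero
by Lemma \ref{lem:HH}. A section gives an equivalence
$\delta_0^* R_n \simeq \delta^* R_n$. The pullback of the two resulting maps
$R_n \to \delta^* R_n$ is an $\bS_{n+1}$-algebra $R_{n+1}$, with a fiber sequence
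$R_1(n) \to R_{n+1} \to R_n$. In particular, it lies in non-negative stems.

Let $Z$ be the cofiber of $\bS_n \otimes_{\bS_{n+1}} R_{n+1} \to R_n$. Compare the
fiber sequence above with the tensor product of
$\bS_1(n) \to \bS_{n+1} \to \bS_n$ and $R_{n+1}$. This gives
$Z \simeq \Sigma \bS_1(n) \otimes_{\bS_n} Z$. If $Z$ lies in stems at least $k$,
then it lies in stems at least $k+1$. Since it lies in non-negative stems,
$Z = 0$.
\end{proof}

\subsection{A module}

Set $Q = \bS_1 \otimes R = R/\lambda$. There is a map $Q \to R_1$ of
$\bS_1$-algebras. By Section \ref{subsctn:filtered}(2), its fiber is
$\Sigma R_1(r)$ as a $Q$-module. Let
\[
N = C(D)[h^{-1}] = C(D)[z_t^{-1}],
\]
regarded as a $Q$-module through $Q \to R_1 \to C(D)$.

\begin{lemma}
\label{lem:End}
$\pi_{-2}\Hom_Q(N, N(n)) = 0$ for $1 \leq n \leq 2c$.
\end{lemma}

\begin{proof}
The element $z_t$ comes from $\bS_1$ and acts invertibly on $N$, so we may
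replace the source by $C(D)$. By Lemma \ref{lem:cells}, the $R_1$-module $C(D)$
has free cells in filtration zero, indexed by a basis of $B \cotens_D \M_2$.
Dividing the Poincar\'e series of $B$ by that of $D$, we see that each cell has
internal degree $d$ and Chow degree $\chi_0$ of the form
\[
d = \sum_{\nu=1}^p (2^{b_\nu} - 1) + 2gT(T-1), \qquad 0 \leq \chi_0 \leq p,
\]
where $g \geq 0$ and all $b_\nu \geq 2t-q$.

Iterating the cofiber sequence $Q \to R_1 \to \Sigma^2 R_1(r)$ gives a filtration
of the $Q$-module $R_1$ with quotients $\Sigma^{2j} Q(jr)$ for $j \geq 0$. It is
exhaustive because $R_1$ lies in non-negative stems. It therefore suffices to
show that $H^*(D)[h^{-1}]$ vanishes in filtration, internal degree, and Chow
degree
\[
f = n + 2 - j(r+2), \qquad d + n - jr, \qquad \chi = \chi_0 + n - jr.
\]
Suppose that a monomial from Lemma \ref{lem:monomials} has this degree. We keep
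the notation of that lemma and of \eqref{eq:rho}. In particular,
$\rho \leq Tf + e$ and $e \leq \chi$.

If $j \geq 1$, then $f \leq -j$ and $e \leq p$, so $(T-1)e \leq d$. Hence
\[
d + n - jr = (T-1)\rho \leq d - jT(T-1).
\]
This is false because $r < T$. So $j = 0$, and
\[
f = n+2 < q, \qquad (T-1)\rho = d+n, \qquad n \leq \chi \leq p + n.
\]

\emph{Step 1: the size of the cell.} We have
\[
p(2^{2t-q} - 1) \leq d \leq (T-1)(Tf + p + n) \leq T^2(n+3) + Tp.
\]
It follows that $p \leq 2^{q+1}(n+3) \leq 2^{2q}$, and that
$e < 2^{2q+1} \leq T/2$. Set $\beta = \sum_\nu 2^{b_\nu - 2t}$. This is a multiple
of $2^{-q}$. Since $T^2 \beta \leq d + p < T^2(n+4)$, we have $\beta < q$.

\emph{Step 2: reduction modulo $T-1$.} Write $\{\beta\}$ for the fractional part
of $\beta$. The number
\[
d + n = T^2 \beta + n - p + 2gT(T-1)
\]
is divisible by $T-1$. Therefore, so is
$T\{\beta\} + (\lfloor \beta \rfloor + n - p)$. The term in parentheses has
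absolute value at most $2^{2q}$. If $\{\beta\} \neq 0$, then $T\{\beta\}$ lies
between $2^{3q}$ and $T - 2^{3q}$, and divisibility is impossible. So $\beta$ is
an integer, and $\beta = p - n$. Moreover $\beta \geq 1$, since otherwise
$p = n = 0$. Substituting gives
\[
\rho = T(\beta + 2g) + \beta.
\]

\emph{Step 3: the shape of the monomial.} By \eqref{eq:rho}, $2^i$ divides
$\rho$, so it divides $\beta$. Thus $2^i \leq \beta$, $i < t$, and $a_i \geq 1$.
Let $\ell = a_i + \cdots + a_{t-1} \geq 1$. Again by \eqref{eq:rho},
\[
T\beta < \rho \leq Tf + e - \ell T/2.
\]
Since $e < T/2$, we conclude that $\beta \leq f - 1 = n+1$ and that
$\ell < 2f < 2q$.

\emph{Step 4: reduction modulo $T$.} We have
\[
e + 2^i a_i + \cdots + 2^{t-1} a_{t-1} \equiv \beta \pmod{T}.
\]
Set $u = e + 2^i - \beta \leq e$. Removing one term $2^i$ shows that $-u$ is
congruent to a sum of $\ell - 1$ powers of $2$. If $u \geq 1$, then Lemma
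\ref{lem:digits} gives $\ell - 1 > t - (2q+1) \geq 2q - 1$, contrary to Step 3.
Hence $e + 2^i \leq \beta \leq n+1$, and
\[
\chi = 2k + e \leq 2^i - 2 + e \leq n - 1.
\]
This contradicts $\chi \geq n$.
\end{proof}

\begin{lemma}
\label{lem:module}
For $1 \leq n \leq r$, there is an $R$-module $M_n$ with a cofiber sequence of
$Q$-modules
\[
\Sigma N(n) \to M_n/\lambda \to N.
\]
Moreover, $M_1 = N$, and there are fiber sequences $N(n) \to M_{n+1} \to M_n$ for
$n < r$.
\end{lemma}

\begin{proof}
The functor $X \mapsto X/\lambda$ is left adjoint to restriction from $Q$-modules
to $R$-modules. By Section \ref{subsctn:filtered}(2), the counit
$X/\lambda \to X$ of a $Q$-module $X$ has fiber $\Sigma X(1)$. This gives the case
$n = 1$.

Suppose that $M_n$ is constructed and $n < r$. By Lemma \ref{lem:End}, the
connecting map $N \to \Sigma^2 N(n)$ is zero. So there is a retraction
$\psi \colon M_n/\lambda \to \Sigma N(n)$, with fiber $N$. Let $M_{n+1}$ be the
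fiber of the adjoint map $M_n \to \Sigma N(n)$. The map $\psi$ factors as
\[
M_n/\lambda \to \Sigma N(n)/\lambda \to \Sigma N(n),
\]
where the first map has fiber $M_{n+1}/\lambda$ and the second has fiber
$\Sigma^2 N(n+1)$. The octahedral axiom gives the required cofiber sequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Adams}]
Let $M = M_r$. By \eqref{eq:rho}, $N$ is concentrated in internal degrees
divisible by $T-1$. Since $r < T-1$, the modules $N(n)$ vanish in internal degree
zero for $1 \leq n < r$. Hence the unit of $N$ lifts to an element $\mu$ of
$\pi_* M$.

The product $\alpha \mu$ is non-zero, because its image in $\pi_* N$ is non-zero.
Its internal degree $d$ is therefore divisible by $T-1$. Now $M/\lambda$ is
concentrated in internal degrees congruent to $0$ or $-r$ modulo $T-1$. In
particular, it vanishes in internal degrees $d-1, \ldots, d-2c$. So
$\lambda^{2c} \colon M^d \to M^{d-2c}$ is an equivalence, and
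$\lambda^{2c} \alpha \mu \neq 0$.
\end{proof}

\section{Torsion in homotopy}
\label{sctn:proofs}

\begin{proof}[Proof of Theorem \ref{thm:ANSS}]
Fix $c \geq 1$, and let $t = 8c + 24$. By Proposition \ref{prop:lift}, there is a
class $\theta$ in the Adams--Novikov $E_2$-term whose Thom reduction is a power
of $z_t$. It has positive stem and positive filtration, so its additive order is
a power of $2$. We may assume that its filtration is even. By the Leibniz rule,
after replacing $\theta$ by $\theta^{2^j}$ for large $j$, it survives to
$E_{2c+2}$.

Suppose that $\theta^m$ is zero in $E_{2c+2}$. By Section \ref{subsctn:ANSS}(1),
it is the reduction of an element $\gamma$ of $\pi_{s,w} S$ with
$\tau^c \gamma = 0$. Since $\Ext$ vanishes in negative Chow degrees, the image of
$\gamma$ in $\pi_s \bS^{0,w}$ lifts to an element $\tilde\gamma$ of
$\pi_s \bS^{2w,w}$. By Section \ref{subsctn:ANSS}(2), the reduction of
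$\tilde\gamma$ modulo $\lambda$ is a power of $z_t$.

Let $\alpha = \tau^c \tilde\gamma$, which has internal degree $2w$ and weight
$w - c$. By Lemma \ref{lem:detect}, its reduction has non-zero image in
$H^*(D)[h^{-1}]$. So $\lambda^{2c}\alpha \neq 0$ by Proposition \ref{prop:Adams}.
On the other hand, $\bS/\lambda$ vanishes in weight $w-c$ and internal degrees
less than $2w-2c$, again because of the Chow degree. Thus all further
$\lambda$-multiples of $\lambda^{2c}\alpha$ are non-zero. This contradicts
$\tau^c \gamma = 0$.

We have shown that $\theta$ is not nilpotent in $E_{2c+2}$. If
$E_{2c+2}$ were equal to $E_\infty$, then $\theta$ would detect a non-nilpotent
element in a positive classical stable stem. Nishida's theorem \cite{N} rules
this out. So there is a non-zero differential of length greater than $2c+1$.
Since $c$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homotopy}]
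By Theorem \ref{thm:ANSS}, there is a non-zero Adams--Novikov differential
$d_{2k+1}$ with $k \geq n$. By Section \ref{subsctn:ANSS}(1), its target is the
reduction of an element $\gamma$ of $\pi_{*,*} S$ with $\tau^k \gamma = 0$. The
target is not a boundary of shorter differentials, so
$\tau^{k-1}\gamma \neq 0$. The element $\tau^{k-n}\gamma$ has the required
property.
\end{proof}

\end{document}
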